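\documentclass[10pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}
\hypersetup{hidelinks}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\sB}{\mathsf B}
\newcommand{\sM}{\mathsf M}
\newcommand{\p}{\partial}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Relativistic expansion into vacuum]{Expansion into vacuum of relativistic
fluids with a linear equation of state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a bounded body of relativistic fluid with pressure $p=K\rho$ that is
released into vacuum in Minkowski space. The sound speed is constant, so the
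existing theories of vacuum boundaries do not apply. For $0<K<1/2$, which
includes radiation, we construct a local piecewise smooth solution for every
smooth bounded domain and all smooth data with positive density. No symmetry,
smallness, irrotationality or compatibility condition is imposed. If the initial
velocity is normal to the boundary, the result holds for all $0<K<1$. The Lorentz
factor is infinite on the vacuum boundary. This boundary is ruled by light rays,
and is null or timelike according as the initial tangential velocity vanishes or
not. For radiation, an open set of data on a ball gives solutions that are global
in time.

The proof opens the rarefaction fan and subtracts an explicit profile, following
Jia and Luo. We carry out the subtraction in the rest frame of the profile, with
a weight that resolves the transition between the null and timelike parts of the
boundary. The vacuum then lies at infinite distance, and the symmetric system has
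uniformly bounded coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem and its motivation}
We consider the relativistic Euler equations
\begin{equation}\label{eq:euler}
\p_\mu T^{\mu\nu}=0,\qquad
T^{\mu\nu}=(1+K)\rho\,u^\mu u^\nu+K\rho\,g^{\mu\nu},
\end{equation}
on $\R^{1+d}$, $d\ge2$, with $g=\operatorname{diag}(-1,1,\dots,1)$. Here $\rho$ is
the energy density, $u$ is a future unit timelike vector, and $0<K<1$. The sound
speed is the constant $c=\sqrt K$. Radiation corresponds to $K=1/d$. In vacuum we
set $T^{\mu\nu}=0$.

The question is how a bounded body of such a fluid moves when it is surrounded by
vacuum. It goes back to Landau's model of high-energy collisions \cite{Landau},
whose plane-symmetric version was solved by Khalatnikov \cite{Khalatnikov}. The
known multidimensional theories of fluid bodies require either a sound speed that
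vanishes at the boundary, or a pressure that vanishes at positive density. A linear
equation of state has neither property. We know of no earlier construction of a
piecewise smooth flow for a bounded body without symmetry.

Three limits have to be controlled together. As $t\to0$, the rarefaction fan
collapses onto the initial boundary. As $\rho\to0$, the velocity tends to the speed
of light. Finally, the vacuum boundary changes its causal type at the points where
the initial tangential velocity vanishes. Such points are always present when the
boundary is a two-sphere.

\subsection{Preparations for the main theorems}
Let $e_0$ be the unit time vector, and identify spatial vectors with $\R^d$. In
the fluid we use
\[
f=\rho^{K/(1+K)},\qquad \phi=\log f,\qquad \beta=u/f .
\]
The future timelike vector $\beta$ determines the state. For $h\in\R^d$ put
\begin{equation}\label{eq:functions}
\gamma=\sqrt{1+|h|^2},\qquad Q=1+(1-K)|h|^2,\qquad
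\tanh\alpha=\frac{c}{\sqrt Q},\qquad G=I+\frac{h\otimes h}{1+\gamma}.
\end{equation}
The boost $\sB(h)$ is given by $\sB(h)e_0=\gamma e_0+h$ and
$\sB(h)x=(h\cdot x)e_0+Gx$ for $x\in\R^d$. We fix a smooth cutoff $\chi$ equal to
$1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

\smallskip\noindent\textbf{Initial data.}
Let $\Omega\subset\R^d$ be a smooth bounded domain, with boundary $S$ and outward
unit normal $N$. Let $(\rho_0,u_0)$ be smooth on $\overline\Omega$ with
$\rho_0>0$, and let the complement be vacuum. On $S$ we write
\[
u_0=\gamma_0(\cosh\eta_0\,e_0+\sinh\eta_0\,N)+h_0,\qquad h_0\cdot N=0 .
\]
The functions $\gamma_0,Q_0,\alpha_0$ are those of \eqref{eq:functions} at $h=h_0$.
We assume that
\begin{equation}\tag{H}\label{H}
K<\tfrac12\qquad\text{or}\qquad h_0\equiv0 .
\end{equation}

\smallskip\noindent\textbf{Interior flow.}
Extend $\log\rho_0$ and the spatial part of $u_0$ to smooth compactly supported
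functions, and let $\beta^{\rm in}$ be the local classical solution. The domain of
dependence $\cD$ of $\Omega$ is bounded by an acoustic characteristic hypersurface
$C_0$ issuing from $S$. We denote by $X_0(t,y)$ its generator from $y\in S$,
parametrized by time. Neither $C_0$ nor $\beta^{\rm in}|_{\cD}$ depends on the
extension.

\smallskip\noindent\textbf{Reference profile.}
For $\sigma\ge0$ and $y\in S$ put $h=e^\sigma h_0(y)$, and define
\begin{equation}\label{eq:profile}
\begin{gathered}
\psi=\eta_0-\alpha_0+\frac1c\Big(\sigma-\log\frac{1+\sqrt Q}{1+\sqrt{Q_0}}\Big),
\qquad \eta=\psi+\alpha,\\
\bar f=f_0e^{-\sigma},\qquad \Lambda=\sB(\sinh\eta\,N)\,\sB(h),\qquad
\xi=\tanh\psi\,N+\frac{\sqrt{1-K}\;h}{\sqrt Q\,\cosh\psi}.
\end{gathered}
\end{equation}
The profile is $\bar\beta=\bar f^{-1}\Lambda e_0$, and $\xi$ is the velocity of
its sound rays. The limit $\xi_\infty(y)=\lim_{\sigma\to\infty}\xi(\sigma,y)$ is a
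unit vector. It equals $N(y)$ if $h_0(y)=0$. Otherwise $\psi$ has a finite limit
$\psi_\infty$, and
$\xi_\infty=\tanh\psi_\infty\,N+h_0/(|h_0|\cosh\psi_\infty)$.

\smallskip\noindent\textbf{Coordinates and norms.}
The opened coordinates $(t,\sigma,y)$ are defined by
\begin{equation}\label{eq:chart}
X(t,\sigma,y)=\big(t,\,y+t\xi(\sigma,y)\big)+\chi(\sigma)Z(t,y),\qquad
Z=X_0(t,y)-\big(t,\,y+t\xi(0,y)\big).
\end{equation}
Thus $\{\sigma=0\}$ is $C_0$. Fix finitely many smooth vector fields $\p_j$ that
span $TS$, and set
\[
m(\sigma,y)=\big(e^{-2\sigma}+|h_0(y)|^2\big)^{1/2}=e^{-\sigma}\gamma .
\]
Let $\cS$ be the class of smooth functions on $(0,t^*]\times[0,\infty)\times S$
that remain bounded after any number of applications of
\[
t\p_t,\qquad \p_\sigma,\qquad m\p_j .
\]
We use the same letter for vector- and matrix-valued functions, and for functions
of $(t,y)$ alone. We write $t^\infty\cS=\bigcap_k t^k\cS$ and call its elements
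\emph{flat}.

\subsection{Main theorems}
\begin{theorem}[Expansion into vacuum]\label{thm:local}
Assume \eqref{H}. There are $t^*>0$ and a bounded distributional solution
$T^{\mu\nu}$ of \eqref{eq:euler} on $[0,t^*]\times\R^d$, attaining the initial
data in $L^1$, with the following properties for $0<t\le t^*$.

\smallskip\noindent\textbf{(i) Boundaries.}
The map $X(t,\cdot,\cdot)$ is a diffeomorphism from $[0,\infty)\times S$ onto the
layer between $C_0$ and the Lipschitz hypersurface
\[
S_t=\{y+t\xi_\infty(y):y\in S\}.
\]
The vacuum boundary $\bigcup_t\{t\}\times S_t$ is ruled by light rays. Along the
ray from $y$ it is null if $h_0(y)=0$, and timelike otherwise.

\smallskip\noindent\textbf{(ii) Matching and vacuum.}
The solution equals $\beta^{\rm in}$ in $\cD$. It is smooth with $\rho>0$ in the
layer, continuous across $C_0$, and vacuum outside $S_t$. The tensor $T^{\mu\nu}$
and the entropy current $f^{1/K}u$ are continuous on $\R^d$, and the entropy
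current is divergence free.

\smallskip\noindent\textbf{(iii) Profile.}
In the layer,
\begin{equation}\label{eq:W}
\beta\circ X=\bar f^{-1}\Lambda(e_0+W),\qquad W\in t\cS,\qquad |W|\le\tfrac12 .
\end{equation}
In particular, $\rho=\rho_0(y)e^{-(1+1/K)\sigma}(1+O(t))$ and
$C^{-1}e^\sigma\le u^0\le Ce^{\sigma/c}$.

\smallskip\noindent\textbf{(iv) Uniqueness and lifespan.}
There is only one solution satisfying \textup{(ii)} and \textup{(iii)}. For fixed
$\Omega$ and $K$, the time $t^*$ can be chosen uniformly when $(\log\rho_0,u_0)$
ranges over a bounded subset of $C^\infty(\overline\Omega)$.
\end{theorem}

For radiation, $\beta_*=(t^2+|x|^2)e_0+2tx$ is an explicit solution in the cone
$|x|<t$, with density $(t^2-|x|^2)^{-d-1}$; see \cite{CNC}. It has infinite
energy. Our second result cuts it off and perturbs it.

\begin{theorem}[Global expansion of radiation]\label{thm:global}
Let $d\ge3$ and $K=1/d$. There is $R_0<1$ such that, for every $R\in(R_0,1)$,
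there are $l\in\mathbb N$ and $\varepsilon>0$ with the following property. Let
$\beta_0$ be smooth on $\overline{B_R}$, with
$\|\beta_0-\beta_*(1,\cdot)\|_{C^l}\le\varepsilon$. Prescribe at $t=1$ the state
$\beta_0$ in $B_R$ and vacuum outside. Then \eqref{eq:euler} has a distributional
solution on $[1,\infty)\times\R^d$ with these data.

It is supported in $|x|\le R+t-1$, and $T^{\mu\nu}$ is continuous for $t>1$. Inside
the body it is smooth except along one characteristic hypersurface. For some
$C>0$, it is smooth in $|x|\le t-C$, where $\rho$ is comparable to
$(t^2-|x|^2)^{-d-1}$.
\end{theorem}

\begin{remark}
We do not treat $K\ge1/2$ with $h_0\not\equiv0$. Assumption \eqref{H} is used only
in Lemma~\ref{lem:solve}. Uniqueness is asserted in the class (ii)--(iii), not
among all weak solutions. The fluid is not coupled to gravity.
\end{remark}

\subsection{Previous works}
We first recall the relativistic results, and then those on rarefaction waves.

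\smallskip\noindent\textbf{The linear equation of state.}
In one space dimension, global weak solutions were constructed by Smoller and
Temple \cite{ST} away from vacuum, and by LeFloch and Yamazaki \cite{LY} with
vacuum. Planar Riemann problems with tangential velocity were solved by Pons,
Mart\'i and M\"uller \cite{PMM}, and for the linear law by Mach and Pi\k{e}tka
\cite{MP}. For fixed $y$, the profile \eqref{eq:profile} is their rarefaction wave.

\smallskip\noindent\textbf{Relativistic bodies in vacuum.}
Rendall \cite{Rendall92} and LeFloch and Ukai \cite{LU} treated gases whose sound
speed decays smoothly to zero. Disconzi, Ifrim and Tataru \cite{DIT} proved
well-posedness at a physical vacuum boundary for $p=\rho^{1+\kappa}$, $\kappa>0$.
Liquid bodies were treated by Oliynyk \cite{Oliynyk} and by Miao, Shahshahani and
Wu \cite{MSW}. In all these works the fluid velocity is timelike up to the
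boundary. In Theorem~\ref{thm:local} it becomes null there.

\smallskip\noindent\textbf{Multidimensional rarefaction waves.}
Alinhac \cite{Alinhac} constructed centered rarefaction waves for symmetrizable
systems, using accurate approximate solutions and a Nash--Moser scheme. Luo and Yu
\cite{LuoYu} gave a geometric construction for irrotational gas dynamics, and Jia
and Luo \cite{JL1} included vorticity. These results stay away from vacuum.
Newtonian flows into vacuum were studied in the analytic class by Bautin and
Deryabin \cite{BD}.

The closest work is that of Jia and Luo \cite{JL2}. They reach the vacuum for
small two-dimensional perturbations of planar Newtonian data, with adiabatic
exponent in $(1,1.3]\cup\{\frac75,\frac53\}$. Their argument uses a symmetrization
that is regular where the sound speed vanishes. That device is not available
for \eqref{eq:euler}.

\subsection{Ideas of the proof}
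We take the following strategy from \cite{JL2}. One works with the first-order
symmetric system in opened coordinates and subtracts an explicit profile. The
subtraction damps the component along the fan, which the characteristic flux does
not control. The remaining terms of size $1/t$ are then beaten by the order of
vanishing of the remainder.

\subsubsection{The rest frame and the weight}
The new step is to find variables in which this strategy is uniform up to vacuum.
We measure the remainder in the frame $\Lambda$, and measure lengths in units of
the local proper time. In this frame the sound cone is fixed, and the vacuum is at
$\sigma=\infty$. A tangential derivative of the profile can cost a factor $m^{-1}$.
It enters the equations divided by the Lorentz factor, which is of size
$\gamma m^{-1/c}$. Since $c<1$, the gain exceeds the loss. This is why a single
class $\cS$ covers both causal types of boundary; see Proposition~\ref{prop:system}.

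\subsubsection{Damping and growth}
The linearized planar operator is triangular. On the component along the fan it
acts as $t\p_t+1$. The other components are carried toward the vacuum. In the rest
frame they grow like powers of time, with exponents at most $K$ and $2K$, and the
second growth is absent if $h_0\equiv0$. The errors due to curvature and to the
variation of the data are $O(t)$. Condition \eqref{H} says that both exponents are
less than one. We can then solve to every order.

\subsubsection{Energy closure}
We remove the residual to infinite order on $C_0$, as in Rendall's treatment of
characteristic data \cite{Rendall90}. The remainder can then be extended by zero
across $C_0$. In the time $\log t$ it grows at most exponentially, at a fixed rate,
whereas the residual decays faster than every exponential. This last step is
familiar from Fuchsian analysis \cite{Kichenassamy}. Theorem~\ref{thm:global}
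follows by a conformal compactification, in the spirit of Serre's argument for
monatomic gases \cite{Serre}.

\subsection{Organization of the paper}
Section~\ref{sec:frame} derives the equations in the opened fan.
Section~\ref{sec:approx} constructs the approximate solution, and
Section~\ref{sec:jets} matches it to the interior flow. Section~\ref{sec:energy}
estimates the remainder. The two theorems are proved in
Sections~\ref{sec:completion} and~\ref{sec:global}.

\section{The symmetric system and the opened fan}\label{sec:frame}

\subsection{The symmetric Euler system}
Let $\Pi=g+u\otimes u$. Where $\rho>0$, the equations \eqref{eq:euler} read
\begin{equation}\label{eq:primitive}
u^\mu\p_\mu\phi+K\p_\mu u^\mu=0,\qquad
u^\mu\p_\mu u^\nu+\Pi^{\mu\nu}\p_\mu\phi=0 .
\end{equation}
The first equation is the conservation of $f^{1/K}u$. Since
$f\,d\beta=du-u\,d\phi$, the system is equivalent to
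\begin{equation}\label{eq:sym}
\sM^{\mu\nu\lambda}(\beta)\,\p_\mu\beta_\lambda=0,\qquad
\sM^{\mu\nu\lambda}=K^{-1}u^\mu u^\nu u^\lambda+u^\mu\Pi^{\nu\lambda}
+u^\nu\Pi^{\mu\lambda}+u^\lambda\Pi^{\mu\nu}.
\end{equation}
This is the form of Ruggeri and Strumia \cite{RS}. The tensor $\sM$ is symmetric,
Lorentz covariant, and homogeneous of degree zero in $\beta$.

At $u=e_0$, contraction with a covector $\zeta=(\zeta_0,\bar\zeta)$ gives the
following quadratic form in a vector $D=(D^0,\bar D)$:
\begin{equation}\label{eq:form}
\zeta_0\big(K^{-1}(D^0)^2+|\bar D|^2\big)-2D^0\,\bar\zeta\cdot\bar D .
\end{equation}
If $|\bar\zeta|\le\zeta_0$, it is at least $(1-c)\zeta_0|D|^2$. If $\zeta=(c,n)$
with $|n|=1$, it equals $c\,|\bar D-D^0n/c|^2$. In that case $\zeta$ is
characteristic, with kernel vector $e_0+n/c$ and ray $e_0-cn$.

\subsection{Plane waves and the profile}
Fix a unit vector $N$, and consider solutions that depend only on $t$ and
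$x_N=N\cdot x$. Write $u=\gamma(\cosh\eta\,e_0+\sinh\eta\,N)+h$ with $h\perp N$,
and put
\[
L=\cosh\eta\,\p_t+\sinh\eta\,\p_{x_N},\qquad
L^\perp=\sinh\eta\,\p_t+\cosh\eta\,\p_{x_N}.
\]
Then $u^\mu\p_\mu=\gamma L$ and $\p_\mu u^\mu=L\gamma+\gamma L^\perp\eta$. Hence
\eqref{eq:primitive} becomes
\[
L(fh)=0,\qquad Q\gamma^{-2}L\phi+KL^\perp\eta=0,\qquad
\gamma^2L\eta+L^\perp\phi=0 .
\]
With $L_\pm=L\pm\tanh\alpha\,L^\perp$ and $\kappa(h)=\sqrt Q/(c\gamma^2)$, this is
\begin{equation}\label{eq:char}
L(fh)=0,\qquad L_\pm\eta\pm\kappa L_\pm\phi=0 .
\end{equation}
The speeds of $L$ and $L_\pm$ are $\tanh\eta$ and $\tanh(\eta\pm\alpha)$.

For the profile \eqref{eq:profile}, the relation $\p_\sigma h=h$ gives
\begin{equation}\label{eq:derivs}
\p_\sigma\psi=\frac1{c\sqrt Q},\qquad
\p_\sigma\alpha=-\frac{c|h|^2}{\gamma^2\sqrt Q},\qquad \p_\sigma\eta=\kappa .
\end{equation}
So $fh$ is constant and $d\eta+\kappa\,d\phi=0$ along the profile. It follows
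that, for fixed $y$, the field $\bar\beta(\sigma(t,x_N))$ solves \eqref{eq:char}
whenever $L_-\sigma=0$. This holds in particular if $x_N=t\tanh\psi(\sigma)$.

Define
\[
n=\frac{\sqrt Q\,N+ch}{\gamma},\qquad v=e_0-cn,\qquad r=e_0+\frac nc,\qquad
\Gamma=\sqrt{(1-K)Q}\,\cosh\psi .
\]
Then $|n|=1$. A variation of $(\phi,\eta,h)$ at fixed $N$ satisfies
\begin{equation}\label{eq:variation}
f\Lambda^{-1}\delta\beta=-\delta\phi\,e_0+\gamma\,\delta\eta\,N+G^{-1}\delta h .
\end{equation}
In particular,
\begin{equation}\label{eq:r}
\bar f\Lambda^{-1}\p_\sigma\bar\beta=r,\qquad \Lambda^{-1}\p_\sigma\Lambda\,e_0=n/c.
\end{equation}
Also $\sB(h)v=\sqrt{(1-K)Q}\,(\cosh\alpha\,e_0-\sinh\alpha\,N)+(1-K)h$, and
therefore
\begin{equation}\label{eq:ray}
\Lambda v=\Gamma\,(e_0+\xi).
\end{equation}

\subsection{Weights and the moving frame}
A \emph{unit} is a positive function which belongs to $\cS$ together with its
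reciprocal. A function $F(h)$ on $\R^d$ has \emph{order} $k$ if
$|\nabla^iF|\le C_i\gamma^{k-i}$ for all $i$.

\begin{lemma}\label{lem:weights}
Functions of $h$ of order zero, and $m^s$ for $s\ge0$, belong to $\cS$. The
functions
\[
e^\psi m^{1/c},\qquad e^\eta m^{1/c},\qquad \Gamma m^{1/c}/\gamma
\]
are units. Moreover, $\cS$ contains
\[
\p_\sigma\log\Gamma,\quad m\p_j\log\Gamma,\quad m\p_j\eta,\quad
\frac1{m\Gamma},\quad\frac{\gamma}{m\Gamma},\quad\frac{\gamma e^{\pm\eta}}{\Gamma}.
\]
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:mderiv}
\p_\sigma h=h,\qquad m\p_jh=\gamma\,\p_jh_0,\qquad
\p_\sigma m=-\gamma^{-2}m,\qquad \p_jm=\gamma^{-1}h\cdot\p_jh_0 .
\end{equation}
Consider the algebra generated by smooth functions of $y$, functions of $h$ of
order zero, and the powers $m^s$, $s\ge0$. Its elements are bounded, and by
\eqref{eq:mderiv} it is stable under $\p_\sigma$ and $m\p_j$. This proves the first
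assertion. It also shows that these derivatives of $\log m$ and $\log\gamma$ lie
in $\cS$.

By \eqref{eq:profile}, $e^\psi m^{1/c}$ is a positive smooth function of $y$ times
$(\gamma/(1+\sqrt Q))^{1/c}$. It is therefore a unit. Since $\alpha\in\cS$ and
$\sqrt Q/\gamma$ is a unit, so are the other two functions. The last list follows
by differentiating logarithms, and because $\gamma/(m\Gamma)$ is a unit times
$m^{1/c-1}$, with $1/c>1$.
\end{proof}

\begin{lemma}\label{lem:frame}
The matrices $\Lambda^{-1}\p_\sigma\Lambda$ and $\Gamma^{-1}\Lambda^{-1}\p_j\Lambda$
belong to $\cS$.
\end{lemma}

\begin{proof}
Identify the Lorentz algebra with bivectors. The form $\sB(h)^{-1}d\sB(h)$ has
boost part $G^{-1}dh$ and rotation part $\pm h\wedge dh/(1+\gamma)$, the sign
depending on the identification. For the factor $\sB(\sinh\eta\,N)$, these parts are
\begin{equation}\label{eq:Nboost}
N\,d\eta+\sinh\eta\,dN\qquad\text{and}\qquad\pm(\cosh\eta-1)\,N\wedge dN .
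\end{equation}
The form $\Lambda^{-1}d\Lambda$ is the sum of $\sB(h)^{-1}d\sB(h)$ and the image of
\eqref{eq:Nboost} under $\sB(-h)$. The action of $\sB(h)$ on bivectors is
\begin{align*}
e_0\wedge x&\mapsto
e_0\wedge\Big(\gamma x-\frac{(h\cdot x)h}{1+\gamma}\Big)+h\wedge x,\\
x\wedge x'&\mapsto x\wedge x'
+\Big(e_0+\frac h{1+\gamma}\Big)\wedge\big((h\cdot x)x'-(h\cdot x')x\big).
\end{align*}
Its entries have order one.

On $\p_\sigma$ we have $dh=h$, $G^{-1}h=h/\gamma$ and $dN=0$, while $d\eta=\kappa$
has order $-1$. This proves the first claim. On $\p_j$ we have
$dh=(\gamma/m)\p_jh_0$ and $d\eta\in m^{-1}\cS$. Every term therefore belongs to
$(\gamma/m)\cS$ or to $\gamma e^{\pm\eta}\cS$. Lemma~\ref{lem:weights} proves the
second claim.
\end{proof}

\subsection{The equations in the opened coordinates}
Let $W^{\rm in}(t,y)$ be defined on $\sigma=0$ by
$\beta^{\rm in}\circ X_0=\bar f^{-1}\Lambda(e_0+W^{\rm in})$. It is smooth up to
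$t=0$ and vanishes there.

\begin{proposition}\label{prop:system}
If $t^*$ is small, then $X$ is a local diffeomorphism for $t>0$. For $|W|\le\frac12$,
the substitution \eqref{eq:W} transforms \eqref{eq:sym} into
\begin{equation}\label{eq:system}
\cP(W):=A^0(W)\,t\p_tW+A^1(W)\,\p_\sigma W+t\sum_jB^j(W)\,m\p_jW+F(W)=0,
\end{equation}
with the following properties.

\textup{(a)} The matrices $A^0,A^1,B^j$ are symmetric, and $A^0\ge c_0I$ for some
$c_0>0$. The coefficients and all their $W$-derivatives lie in $\cS$, uniformly
in $W$.

\textup{(b)} Let $\cL=\bar A^0t\p_t+\bar A^1\p_\sigma+\bar C$ be, for each fixed
$y$, the linearization of the planar equations at the profile, in the same
variables. Its coefficients are in $\cS$ and do not depend on $t$. We have
$\cP(0)\in t\cS$, and for $k\ge1$,
\begin{equation}\label{eq:linearize}
W\in t\cS,\ D\in t^k\cS\quad\Longrightarrow\quad
\cP(W+D)-\cP(W)-\cL D\in t^{k+1}\cS .
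\end{equation}

\textup{(c)} On $\sigma=0$, the matrix $A^1(W^{\rm in})$ is nonnegative. Its kernel
is spanned by a smooth vector $r_*(t,y)=r(0,y)+O(t)$. Every smooth $W$ with trace
$W^{\rm in}$ satisfies
\begin{equation}\label{eq:constraint}
r_*\cdot\cP(W)=0\quad\text{on }\sigma=0 .
\end{equation}
\end{proposition}

\begin{proof}
\textit{1. The coordinate vectors in the rest frame.}
Let $\tau=t/\Gamma$, and let $\epsilon_i$, $1\le i\le d-1$, be a local orthonormal
frame of $S$. Since $h$ is tangent to $S$, so is $G^{-1}\epsilon_i$. Write $Y_i$ for
the derivative in that direction. It is a combination of the $\p_j$ with
coefficients in $\cS$.

First omit the term $\chi Z$ in \eqref{eq:chart}. By \eqref{eq:ray},
$X=(0,y)+\tau\Lambda v$. A vector $e$ tangent to $S$ satisfies
$\Lambda^{-1}e=Ge-(h\cdot e)e_0$. Lemmas~\ref{lem:weights} and~\ref{lem:frame} give
\begin{equation}\label{eq:columns}
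\Lambda^{-1}t\p_tX=\tau v,\qquad \Lambda^{-1}\p_\sigma X=\tau w,\qquad
\Lambda^{-1}\tau Y_iX\in\tau\,(s_i+t\cS),
\end{equation}
where
\[
w=\Lambda^{-1}\p_\sigma\Lambda\,v+\p_\sigma v-(\p_\sigma\log\Gamma)\,v\in\cS,
\qquad s_i=\epsilon_i-\gamma^{-1}(h\cdot\epsilon_i)\,e_0\in\cS .
\]

Let $\zeta=(c,n)$, that is, $\zeta=g(n-ce_0,\cdot)$. Then $\zeta(v)=\zeta(s_i)=0$
and $\zeta(\p_\sigma v)=0$. By \eqref{eq:r} and the antisymmetry of
$\Lambda^{-1}\p_\sigma\Lambda$ with respect to $g$,
\[
\zeta(w)=(1-K)/c>0 .
\]
The $N$-component of $v$ is $-c\sqrt Q/\gamma\le-c\sqrt{1-K}$. The $s_i$ have no
$N$-component, and their tangential parts are orthonormal. So the matrix with
columns $v,w,s_1,\dots,s_{d-1}$ has a bounded inverse.

At $\sigma=0$, the covector $\zeta\circ\Lambda^{-1}$ is characteristic, annihilates
$TS$ and points outward. It is the conormal of $C_0$, and its ray is $\Lambda v$.
Hence $\p_tX_0(0,y)=e_0+\xi(0,y)$, and $Z/t^2$ is smooth. Restoring $\chi Z$
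therefore changes $v$, $w$ and $s_i$ in \eqref{eq:columns} by elements of $t\cS$.

For small $t^*$ the perturbed matrix is still invertible in $\cS$. So $X$ is a
local diffeomorphism, and the vector fields $E_\mu=\Lambda e_\mu$ satisfy
\begin{equation}\label{eq:inverse}
\tau E_\mu=\theta^0_\mu\,t\p_t+\theta^1_\mu\,\p_\sigma
+\sum_i\vartheta^i_\mu\,\tau Y_i,\qquad \theta^0,\theta^1,\vartheta^i\in\cS .
\end{equation}
Up to $t\cS$, these coefficients are the entries of the inverse of
$(v,w,s_1,\dots,s_{d-1})$.

\smallskip\noindent\textit{2. The system.}
Put $\omega=\Lambda^{-1}d\Lambda-d\log\bar f$. By covariance and homogeneity,
\eqref{eq:sym} is equivalent to
\[
\sM^\mu(e_0+W)\big[\tau E_\mu W+\omega(\tau E_\mu)(e_0+W)\big]=0,
\]
where $\sM^\mu$ is the symmetric matrix obtained by lowering the last two indices.
We insert \eqref{eq:inverse}. By the two lemmas, $\omega(t\p_t)=0$,
$\omega(\p_\sigma)\in\cS$ and $\omega(\tau Y_i)\in t\cS$. Moreover, $\tau Y_i$ is a
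combination of the $m\p_j$ with coefficients in $t\cS$. This gives
\eqref{eq:system}, with $A^0=\theta^0_\mu\sM^\mu$ and $A^1=\theta^1_\mu\sM^\mu$.

The covector $\theta^0_\mu=\Gamma^{-1}dt(E_\mu)$ is timelike. By \eqref{eq:ray},
$\theta^0_0\ge1/(1+c)$. The vector $e_0+W$ stays in a compact subset of the future
cone, so \eqref{eq:form} gives $A^0\ge c_0I$. This proves (a).

For the planar problem at a fixed point $y$, use the chart
$(t,\sigma,y')\mapsto(t,y'+t\xi(\sigma,y))$ with $y'\perp N(y)$. Its columns are
exactly $v,w,s_i$. The planar equations are thus obtained from \eqref{eq:system} by
dropping the tangential derivatives and the $t\cS$ parts of the coefficients. They
have the solution $W=0$. Taylor's formula now proves (b).

\smallskip\noindent\textit{3. The boundary.}
On $\sigma=0$, the covector $\theta^1$ represents $\tau\,d\sigma$, which is conormal
to $C_0$. At $t=0$ it equals $\zeta/\zeta(w)$. The assertions on
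$A^1(W^{\rm in})$ follow from \eqref{eq:form}. Since $r_*\cdot A^1(W^{\rm in})=0$,
the left side of \eqref{eq:constraint} depends only on the trace of $W$. It
vanishes for the function $W$ that represents $\beta^{\rm in}$ near $C_0$. This
proves (c).
\end{proof}

\section{The planar operator and approximate solutions}\label{sec:approx}

\subsection{Damping by subtraction of the profile}
Decompose a vector as
\begin{equation}\label{eq:decomp}
D=z\,r+a+b\,N,\qquad z,b\in\R,\quad a\in T_yS .
\end{equation}
This change of variables and its inverse have coefficients in $\cS$.

\begin{lemma}\label{lem:triangular}
The $a$-, $b$- and $z$-components of $(\bar A^0)^{-1}\cL D$ are
\begin{align}
&(t\p_t+\mu_0\p_\sigma)a-\mu_0\big(I-\gamma^{-2}h\otimes h\big)a,\label{eq:a}\\
&(t\p_t+\mu_+\p_\sigma)b-\mu_+\gamma^{-2}|h|^2\,b
-\mu_+\gamma^2\nabla\kappa\cdot a,\label{eq:b}\\
&(t\p_t+1)z+\ell(a,b,\p_\sigma a,\p_\sigma b).\label{eq:z}
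\end{align}
Here $\ell$ is linear with coefficients in $\cS$. The speeds $\mu_0,\mu_+$ are units
that do not depend on $t$, and uniformly in $y$,
\begin{equation}\label{eq:speeds}
\mu_0\le K+Ce^{-\sigma},\qquad \mu_+\le2K+Ce^{-\sigma}.
\end{equation}
Moreover, for every scalar function $z$,
\begin{equation}\label{eq:damping}
\cL(zr)=\big[(t\p_t+1)z\big]\,\bar A^0r .
\end{equation}
\end{lemma}

\begin{proof}
For any function $x_0(\sigma)$, the relation $x_N=t\tanh\psi+\varepsilon x_0$
locally defines a solution of $L_-\sigma=0$, and hence a planar flow. Differentiate
in $\varepsilon$ and use \eqref{eq:r}. This gives $\cL(t^{-1}z_0(\sigma)r)=0$ for
every function $z_0$. Thus $\bar A^1r=0$ and
$\bar A^1\p_\sigma r+\bar Cr=\bar A^0r$, which proves \eqref{eq:damping} and
\eqref{eq:z}.

In the coordinates $x_N=t\tanh\psi$, the fields $L$ and $L_+$ of the profile are
proportional to $t\p_t+\mu_0\p_\sigma$ and $t\p_t+\mu_+\p_\sigma$. By
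\eqref{eq:derivs},
\[
\mu_0=\frac{\tanh\eta-\tanh\psi}{\p_\sigma\tanh\psi}
=K\,\frac{1-\tanh\eta\tanh\alpha}{1-\tanh^2\alpha},\qquad
\mu_+=\frac{\tanh(\eta+\alpha)-\tanh\psi}{\p_\sigma\tanh\psi}
=\frac{2\mu_0}{1+\tanh\eta\tanh\alpha}.
\]
These are units because $0<\tanh\alpha\le c<1$. Lemma~\ref{lem:weights} gives
$\tanh\alpha\,(1-\tanh\eta)\le C\gamma^{-1}m^{2/c}\le Ce^{-\sigma}$. Hence
\[
\mu_0=\frac K{1+\tanh\alpha}+O(e^{-\sigma}),\qquad
\mu_+=\frac{2K}{(1+\tanh\alpha)^2}+O(e^{-\sigma}),
\]
and \eqref{eq:speeds} follows.

By \eqref{eq:variation}, a variation $D$ of the profile has components
\[
z=-\delta\phi,\qquad a=\bar f^{-1}G^{-1}\delta(fh),\qquad
b=\gamma(\delta\eta+\kappa\,\delta\phi).
\]
We linearize \eqref{eq:char}. On the profile, $d(fh)$ and $d\eta+\kappa\,d\phi$
vanish identically, so the variations of $L$ and $L_+$ do not contribute. The first
equation gives $L(\bar fGa)=0$. Since
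$G^{-1}\p_\sigma G=\gamma^{-2}h\otimes h$, this is the vanishing of \eqref{eq:a}.

The equation along $L_+$ gives
$L_+(b/\gamma)+\delta\kappa\,L_+\phi-\delta\phi\,L_+\kappa=0$. Here
$\delta\kappa=\nabla\kappa\cdot(Ga-h\,\delta\phi)$ and
$L_+\kappa=-(h\cdot\nabla\kappa)L_+\phi$. Therefore
$L_+(b/\gamma)=(\nabla\kappa\cdot Ga)\,L_+\sigma$. Since $\kappa$ is radial,
$G\nabla\kappa=\gamma\nabla\kappa$, and we obtain the vanishing of \eqref{eq:b}.

Both expressions are linear combinations of the components of $\cL D$. Such a
combination is determined by its $t\p_t$ terms, because $\bar A^0$ is invertible.
They are therefore the stated components.
\end{proof}

\subsection{Solving the planar equation}
\begin{lemma}\label{lem:solve}
Assume \eqref{H}, and let $k\ge1$. Given $\Phi\in t^k\cS$, and values in $t^k\cS$ for
$a$ and $b$ on $\sigma=0$, the equation $\cL D=\Phi$ has a solution $D\in t^k\cS$.
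It is the only solution in $t\cS$ with these boundary values.
\end{lemma}

\begin{proof}
Put $\tilde a=t^{-k}a$. By \eqref{eq:a}, the equation for $a$ takes the form
\begin{equation}\label{eq:transport}
\big(\p_\sigma+\mu_0^{-1}t\p_t\big)\tilde a
=\big(I-\gamma^{-2}h\otimes h-k\mu_0^{-1}\big)\tilde a+\Phi_a,\qquad\Phi_a\in\cS .
\end{equation}
Followed backward, each characteristic reaches $\sigma=0$ at a smaller positive
time. So $\tilde a$ is uniquely determined. By \eqref{eq:speeds} and $K<1$, there are
$\delta,\sigma_1>0$ such that the symmetric matrix on the right is at most
$-\delta I$ for $\sigma\ge\sigma_1$. It is bounded for $\sigma\le\sigma_1$. Hence
$\tilde a$ is bounded.

The field $t\p_t$ commutes with the operator in \eqref{eq:transport}. By
\eqref{eq:mderiv}, $[\p_\sigma,m\p_j]=-\gamma^{-2}m\p_j$. Apply $i$ fields $m\p_j$
and any power of $t\p_t$ to the equation. The matrix on the right acquires the
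favorable term $-i\gamma^{-2}I$. The new source terms contain fewer than $i$
tangential derivatives of $\tilde a$, together with powers of $t\p_t$. Induction on
$i$ bounds all these derivatives. The equation then bounds the
$\sigma$-derivatives. Thus $a\in t^k\cS$.

The same argument applies to $t^{-k}b$, since $\gamma^2\nabla\kappa$ has order zero.
The coefficient on the right is now
\[
\gamma^{-2}|h|^2-k\mu_+^{-1}.
\]
If $K<1/2$, it is at most $-\delta$ for large $\sigma$, by \eqref{eq:speeds}. If
$h_0\equiv0$, it equals $-k/\mu_+\le-\delta$. Hence $b\in t^k\cS$.

Finally, \eqref{eq:z} reads $(t\p_t+1)z=\Phi_z$ with $\Phi_z\in t^k\cS$. Its only
bounded solution is $z=t^{-1}\int_0^t\Phi_z\,dt'$, which lies in $t^k\cS$.
\end{proof}

\subsection{Approximate solutions of infinite order}
\begin{proposition}\label{prop:approx}
After decreasing $t^*$, there is $W_1\in t\cS$ such that $W_1=W^{\rm in}$ on
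$\sigma=0$ and $\cP(W_1)$ is flat.
\end{proposition}

\begin{proof}
Suppose that $W\in t\cS$ satisfies, for small $t$,
\begin{equation}\label{eq:induction}
\cP(W)\in t^k\cS,\qquad W|_{\sigma=0}-W^{\rm in}\in t^k\cS .
\end{equation}
For $k=1$ we take $W=0$. By Lemma~\ref{lem:solve}, there is $D_k\in t^k\cS$ with
$\cL D_k=-\cP(W)$, whose $a$- and $b$-components on $\sigma=0$ are those of
$W^{\rm in}-W$. Put $W'=W+D_k$. Then $\cP(W')\in t^{k+1}\cS$ by
\eqref{eq:linearize}, and
\[
W'|_{\sigma=0}-W^{\rm in}=z(t,y)\,r(0,y),\qquad z\in t^k\cS .
\]

The function $W'-\chi(\sigma)zr$ has trace $W^{\rm in}$, so it satisfies
\eqref{eq:constraint}. By \eqref{eq:linearize} and \eqref{eq:damping}, this gives
\[
(r\cdot\bar A^0r)\,(t\p_t+1)z\in t^{k+1}\cS\quad\text{on }\sigma=0 .
\]
Hence $z\in t^{k+1}\cS$, and $W'$ satisfies \eqref{eq:induction} with $k+1$ in
place of $k$.

Let $W=\sum_k\chi(t/\varepsilon_k)D_k$. We choose $\varepsilon_k$ so small that the
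$k$th term, divided by $t^{k-1}$, has size at most $2^{-k}$ together with its first
$k$ derivatives in the sense of $\cS$. Then $W\in t\cS$, and \eqref{eq:induction}
holds for every $k$. The function
$W_1=W-\chi(\sigma)(W|_{\sigma=0}-W^{\rm in})$ has the required properties.
\end{proof}

\section{Boundary matching and normal derivatives}\label{sec:jets}
We now correct $W_1$ so that its residual can be extended smoothly by zero across
$C_0$.

\begin{proposition}\label{prop:jets}
After decreasing $t^*$, there is $W_2\in t\cS$ with $|W_2|\le\frac14$ and
$W_2=W^{\rm in}$ on $\sigma=0$, such that $\cR=\cP(W_2)$ is flat and vanishes to
infinite order on $\sigma=0$.
\end{proposition}

\begin{proof}
We look for a formal series $W_1+\sum_{i\ge1}\sigma^iV_i(t,y)$ with flat
coefficients. Let $\mathcal A=A^1(W^{\rm in})|_{\sigma=0}$. After substitution in
$\cP$, the coefficient of $\sigma^i$ is
\[
(i+1)\,\mathcal AV_{i+1}+\Phi_i .
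\]
Here $\Phi_i$ depends only on $V_1,\dots,V_i$ and their derivatives in $(t,y)$. It is
flat if they are. By Proposition~\ref{prop:system}(c), this coefficient can be made
zero exactly when $r_*\cdot\Phi_i=0$. In that case $V_{i+1}$ is determined, and is
flat, up to a multiple $z_{i+1}r_*$.

For $i=0$, the condition is \eqref{eq:constraint}. For $i\ge1$ we use the free
function $z_i$. The derivatives of $V_i$ enter $\Phi_i$ only through
$A^0t\p_tV_i+t\sum_j B^jm\p_jV_i$. After division by $r_*\cdot A^0r_*>0$, the
condition $r_*\cdot\Phi_i=0$ becomes
\begin{equation}\label{eq:ode}
t(\p_t+Y)z_i+\lambda_iz_i+\nu_iz_i^2=\varphi_i .
\end{equation}
Here $Y$ is a vector field on $S$ depending smoothly on $t\in[0,t^*]$, the
coefficients $\lambda_i,\nu_i$ lie in $\cS$, and $\varphi_i$ is flat. The quadratic
term comes from $A^1(W)\p_\sigma W$ and occurs only for $i=1$.

Use the flow of $\p_t+Y$ to remove $Y$. If $\nu_i=0$, a solution on the whole time
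interval is
\begin{equation}\label{eq:odesol}
z_i(t)=\int_0^t\exp\Big(-\int_{t'}^t\lambda_i\,\frac{dt''}{t''}\Big)\,
\varphi_i(t')\,\frac{dt'}{t'} .
\end{equation}
The exponential and each of its $y$-derivatives are bounded by a power of $t/t'$.
Hence $z_i$ is flat.

For $i=1$, replace $\varphi_1$ by $\varphi_1-\nu_1z_1^2$ in \eqref{eq:odesol}. Fix
$M>\sup|\lambda_1|+1$. On a short interval, the resulting map is a contraction of
the unit ball for the norm $\sup t^{-M}|z_1|$. The quadratic term doubles the order
of vanishing, so the fixed point is $O(t^k)$ for every $k$. Its difference quotients
in $y$ satisfy linear equations of the type just solved. Induction on the number of
derivatives shows that $z_1$ is flat. Only this step shortens the time interval.

Set $W_2=W_1+\sum_i\chi(\sigma/\varepsilon_i)\sigma^iV_i$. If $\varepsilon_i\to0$
fast enough, the series converges in $t^\infty\cS$ and has the prescribed Taylor
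expansion at $\sigma=0$. A further decrease of $t^*$ gives $|W_2|\le\frac14$.
\end{proof}

\section{Energy estimates}\label{sec:energy}

\subsection{The remainder equation}
Put $s=\log t$ and $W=W_2+V$. Equation \eqref{eq:system} becomes
\begin{equation}\label{eq:remainder}
\hat A^0(V)\p_sV+\hat A^1(V)\p_\sigma V+\sum_j\hat B^j(V)\,m\p_jV=\hat C(V)V-\cR .
\end{equation}
For $|V|\le\frac14$, the coefficients have the properties in
Proposition~\ref{prop:system}(a).

We extend them to $\sigma<0$ with the same properties, so that $\hat A^0=I$ and the
other coefficients vanish for $\sigma\le-1$. We extend $m$ to a smooth positive
function equal to $1$ for $\sigma\le-1$, and we extend $\cR$ by zero. By
Proposition~\ref{prop:jets}, the extended residual is smooth and flat on
$\R\times S$.

\subsection{Uniformly local estimates}
For $(\sigma_0,y_0)\in\R\times S$, put $m_0=m(\sigma_0,y_0)$ and consider the box
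\[
|\sigma-\sigma_0|<2,\qquad \operatorname{dist}(y,y_0)<2\delta_0m_0 .
\]
By \eqref{eq:mderiv}, $|\p_\sigma\log m|$ and $|\p_jm|$ are bounded. So, for a small
fixed $\delta_0$, the function $m$ is uniformly comparable to $m_0$ on the box.

As coordinates on the box we use $\sigma-\sigma_0$ and normal coordinates at $y_0$
divided by $\delta_0m_0$. The coordinate fields and the fields $\p_\sigma,m\p_j$ are
then combinations of each other, with uniformly smooth coefficients. Let $\|V\|_l$
be the supremum of the $H^l$ norms of $V$ over all boxes. Each box is covered by a
bounded number of boxes of half size, so using these instead gives an equivalent
norm.

\begin{lemma}\label{lem:step}
Let $l_0=d+2$. There are $\delta_1,\varepsilon_1>0$ and constants $C_l$, $l\ge l_0$,
with the following property. Let $J=[s_0,s_1]$ with $s_1\le\log t^*$ and
$s_1-s_0\le\delta_1$. Suppose that all norms of $V(s_0)$ are finite, and that
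\[
\|V(s_0)\|_{l_0}+\sup_J\|\cR\|_{l_0}\le\varepsilon_1 .
\]
Then \eqref{eq:remainder} has a smooth solution on $J$ with $|V|\le\frac14$, and
\begin{equation}\label{eq:step}
\sup_J\|V\|_l\le C_l\Big(\|V(s_0)\|_l+\sup_J\|\cR\|_l\Big),\qquad l\ge l_0 .
\end{equation}
\end{lemma}

\begin{proof}
We use the classical theorem for quasilinear symmetric hyperbolic systems on $\R^d$;
see \cite{Kato} and \cite[Chapter~2]{Majda}. Suppose that the coefficients are
bounded with all derivatives, and that the time matrix is uniformly positive. Then
data and forcing that are small in $H^{l_0}$ give a solution on a fixed time
interval. It is unique in cones of a fixed opening. As long as $V$ is bounded in
$C^1$, Moser's inequalities give an energy estimate that is linear in the $H^l$ norm
of $V$ and of the forcing, for each $l\ge l_0$.

In each box, \eqref{eq:remainder} is such a system, with bounds independent of the
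box and of $s_0$. Cut off the data and the forcing outside the box of three-quarter
size, and extend the coefficients to $\R^d$. For small $\delta_1$, the resulting
solution on the half-size box does not depend on these choices, by finite speed of
propagation. The local solutions agree on overlaps for the same reason. Taking the
supremum of the local estimates gives \eqref{eq:step}.
\end{proof}

\subsection{Closing the estimates}
\begin{proposition}\label{prop:exact}
After decreasing $t^*$, the system $\cP(W)=0$ has a solution $W\in t\cS$ with
$|W|\le\frac12$ and $W=W^{\rm in}$ on $\sigma=0$. There is no other solution with
these properties.
\end{proposition}

\begin{proof}
\textit{1. Construction from positive time.}
Solve \eqref{eq:remainder} with $V=0$ at $s=s_0$, and put $s_i=s_0+i\delta_1$. Given
$l\ge l_0$, take any $M$ with $e^{M\delta_1}\ge2C_l$. Since $\cR$ is flat,
$\|\cR(s)\|_l\le C_{l,M}e^{Ms}$. If
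$\|V(s_i)\|_l\le C_{l,M}e^{M\delta_1}e^{Ms_i}$, then \eqref{eq:step} gives
\[
\sup_{[s_i,s_{i+1}]}\|V\|_l\le2C_l\,C_{l,M}\,e^{Ms_{i+1}}
\le C_{l,M}e^{M\delta_1}e^{Ms_{i+1}} .
\]
By induction,
\begin{equation}\label{eq:uniform}
\|V(s)\|_l\le C_{l,M}e^{2M\delta_1}e^{Ms}
\end{equation}
as long as Lemma~\ref{lem:step} applies. Use this first with $l=l_0$ and one fixed
$M$. If $t^*$ is small, the smallness condition of the lemma holds at every step,
independently of $s_0$. So $V$ exists up to $\log t^*$, and \eqref{eq:uniform} holds
there for all $l$ and all large $M$.

\smallskip\noindent\textit{2. The trace on $C_0$.}
For $\sigma\le-1$ the equation is $\p_sV=0$, so $V=0$. For $-1\le\sigma\le0$ we have
$\cR=0$. Since $V$ is bounded in $C^1$, the equation there gives
\[
\Big|\hat A^0(0)\p_sV+\hat A^1(0)\p_\sigma V+\sum_j\hat B^j(0)m\p_jV\Big|\le C|V| .
\]
In the energy identity on this region, the outgoing flux through $\sigma=0$ is
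$V\cdot A^1(W^{\rm in})V\ge0$. Gronwall's inequality gives $V=0$ for $\sigma\le0$.

\smallskip\noindent\textit{3. The limit.}
The bounds \eqref{eq:uniform} and the equation control all derivatives of $V$,
independently of $s_0$. Let $s_0\to-\infty$ along a subsequence that converges in
$C^\infty_{\rm loc}$. The limit is a flat solution with zero trace on $\sigma=0$,
and $W=W_2+V$ is the required solution.

\smallskip\noindent\textit{4. Uniqueness.}
Let $D\in t\cS$ be the difference of two solutions. It vanishes on $\sigma=0$. If
$D\in t^k\cS$, then $\cL D\in t^{k+1}\cS$ by \eqref{eq:linearize}, and hence
$D\in t^{k+1}\cS$ by Lemma~\ref{lem:solve}. So $D$ is flat. Put
\[
\mathcal E(t)=\int_0^\infty\!\!\int_SD\cdot A^0(W)D\;e^{-\sigma}\,dy\,d\sigma .
\]
The functions $\p_j(mB^j(W))$ are bounded, by \eqref{eq:mderiv}, and there are no
boundary terms. The energy identity gives $t\mathcal E'\le C\mathcal E$. Therefore
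$\mathcal E(t)\le(t/t')^C\mathcal E(t')$ for $t'<t$. Letting $t'\to0$ gives $D=0$.
\end{proof}

\section{Completion of the solution and proof of Theorem~\ref{thm:local}}
\label{sec:completion}

\subsection{The boundaries}
By Lemma~\ref{lem:weights}, $\xi-N\in m^{1/c}\cS$. Since $1/c>1$, the derivatives
$\p_j\xi$ are bounded. From \eqref{eq:derivs} and $\p_\sigma(h/\sqrt Q)=h/Q^{3/2}$
we also obtain
\[
|\p_\sigma\xi|\le C\gamma^{-1}m^{1/c}\le Ce^{-\sigma}.
\]
Thus $\xi\to\xi_\infty$ uniformly, and $\xi_\infty$ is Lipschitz.

Fix a small $t>0$. For every $\sigma\in[0,\infty]$, the spatial part of
$X(t,\sigma,\cdot)$ differs from the inclusion of $S$ by $O(t)$ in the Lipschitz
norm. Its image is therefore a normal graph over $S$. The height $H(\sigma,\cdot)$
is continuous for $\sigma\le\infty$ and smooth for $\sigma<\infty$.

Since $X$ is a local diffeomorphism, $\p_\sigma H$ never vanishes. At $\sigma=0$ it
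equals $t\,\p_\sigma\tanh\psi+O(t^2)>0$. Hence $H$ increases strictly with $\sigma$,
and the graphs foliate the layer between $C_0$ and $S_t$.

The function $\xi_\infty$ is smooth where $h_0\ne0$. It is also differentiable at
the zeros of $h_0$, because $\xi_\infty-N=O(|h_0|^{1/c})$. The tangent hyperplane of
the vacuum boundary is spanned by the null vector $e_0+\xi_\infty$ and the vectors
$e+t\p_e\xi_\infty$, $e\in T_yS$. It is null if the first vector is orthogonal to
the others, and timelike otherwise. As $|\xi_\infty|=1$, the inner product is
$\xi_\infty\cdot e$. This vanishes for all $e$ exactly when $h_0(y)=0$. We have
proved (i).

\subsection{Conservation laws and the initial trace}
Define the solution as $\beta^{\rm in}$ in $\cD$, by \eqref{eq:W} and
Proposition~\ref{prop:exact} in the layer, and as vacuum elsewhere. It is continuous
across $C_0$ because $W=W^{\rm in}$ there.

Since $|W|\le\frac12$, the function $f$ is comparable to $e^{-\sigma}$. The Lorentz
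factor $u^0$ is comparable to $\gamma m^{-1/c}=e^\sigma m^{1-1/c}$, and
$e^{-\sigma}\le m\le C$. This proves (iii). It also gives
\begin{equation}\label{eq:decay}
|T^{\mu\nu}|\le C\rho\,(u^0)^2\le Ce^{-(1/c-1)^2\sigma},\qquad
f^{1/K}u^0\le Ce^{-(1/K-1/c)\sigma}.
\end{equation}
So $T^{\mu\nu}$ and the entropy current are bounded, and they tend to zero at the
vacuum boundary.

Integrate the conservation laws against a test function over the part of
$\cD\cup\{\sigma\le\sigma_1\}$ in which $t\ge\delta$. There is no contribution from
$C_0$. The hypersurfaces $\sigma=\sigma_1$ have uniformly bounded area, so by
\eqref{eq:decay} their contribution tends to zero as $\sigma_1\to\infty$. The layer
has volume $O(t)$. Hence the data are attained in $L^1$, and we may let
$\delta\to0$. This proves the weak formulation and (ii).

\subsection{Uniqueness and lifespan}
Uniqueness follows from Proposition~\ref{prop:exact}. For the lifespan, extend the
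data by a continuous linear operator \cite{Seeley}. A bounded family of data then
gives a bounded family of interior flows on a common time interval.

All estimates in Sections~\ref{sec:frame}--\ref{sec:energy} use only upper bounds
for derivatives of $\log\rho_0$, $u_0$ and $\beta^{\rm in}$. None of them uses a
lower bound for $|h_0|$. The parameters $\varepsilon_k$ in the two summations, and
the finitely many reductions of $t^*$, can therefore be chosen for the whole family.
This proves (iv) and completes the proof of Theorem~\ref{thm:local}. \qed

\section{Global solutions and proof of Theorem~\ref{thm:global}}\label{sec:global}

\subsection{Conformal compactification}
Let $K=1/d$ with $d\ge3$, so that \eqref{H} holds and $T^{\mu\nu}$ is traceless. If
$g$ is replaced by $\Theta^2g$, then $\Theta^{-d-3}T^{\mu\nu}$ is again divergence
free, also in the sense of distributions. It is the tensor of the same vector field
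$\beta$. Thus conformal maps that preserve the time orientation act on solutions by
pushing $\beta$ forward. Multiplication of $\beta$ by a positive constant is also a
symmetry.

For $0<R<1$, define $\Psi(t,x)=(t',x')$ by
\[
t'=\frac1R-\frac{1-R^2}{R}\,\frac{t}{t^2-|x|^2},\qquad
x'=\frac{1-R^2}{R}\,\frac{x}{t^2-|x|^2}.
\]
This is a conformal map from the cone $|x|<t$ onto the cone
$\mathcal C=\{|x'|<1/R-t'\}$. It sends $\beta_*$ to a constant multiple of $e_0$,
which we normalize to $e_0$.

The slice $t=1$ is mapped to a spacelike graph $\Sigma$ over $\R^d$. The image of
$\overline{B_R}$ is the compact cap $\Sigma_0=\Sigma\cap\{|x'|\le1\}$. Its boundary
is the unit sphere at $t'=0$. The cap lies in $t'\ge0$, and the rest of $\Sigma$
lies in $t'<0$.

\subsection{Choice of the parameters}
There are a time $t^*\in(0,1)$ and a neighborhood $\mathcal U$ of the constant state
$e_0$ in $C^\infty(\overline{B_1})$ such that Theorem~\ref{thm:local} applies on
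$[0,t^*]$ to all data in $\mathcal U$. Otherwise there would be a sequence of data
converging to $e_0$ with lifespans tending to zero. Such a sequence is bounded,
which contradicts Theorem~\ref{thm:local}(iv).

Fix $c'\in(c,1)$, and choose $R_0$ so that
\begin{equation}\label{eq:R}
1/R-1<(1-c')\,t^*\qquad\text{for }R\in(R_0,1).
\end{equation}
Now fix such an $R$. The datum $\beta_0$ gives a perturbation of $e_0$ on $\Sigma_0$.
Extend the cap to a spacelike graph that is flat outside a compact set, and extend
the perturbation to it by a continuous linear operator.

If $l$ is large and $\varepsilon$ is small, the classical theory gives a smooth
solution $\beta^{\rm in}$ on the slab $0\le t'\le1/R$ with these data. It is as close
to $e_0$ as we wish in any fixed $C^k$ norm. We may therefore assume that its
restriction to $\{0\}\times\overline{B_1}$ lies in $\mathcal U$, and that its
characteristic speeds are less than $c'$.

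\subsection{Construction of the solution}
Apply Theorem~\ref{thm:local} to this restriction. The domain of dependence of $B_1$
contains the cone $|x'|<1-c't'$. This cone contains the interior of the spacelike
cap $\Sigma_0$. By \eqref{eq:R}, it also contains $\mathcal C\cap\{t'\ge t^*\}$.

On $\mathcal C$, use the solution of Theorem~\ref{thm:local} for $0\le t'\le t^*$
and $\beta^{\rm in}$ for $t'\ge t^*$. The two agree near $t'=t^*$. In the part of
the future of $\Sigma$ where $t'<0$, we have $|x'|>1$, and we take vacuum there. This
defines a solution on the whole future of $\Sigma$ in $\mathcal C$. It has the
prescribed data on $\Sigma_0$ and vacuum data on the rest of $\Sigma$. By
Theorem~\ref{thm:local}(i), it is supported in the causal future of $\Sigma_0$.

Pull this solution back by $\Psi$. We obtain a solution on $\{t\ge1,\ |x|<t\}$,
supported in $|x|\le R+t-1$. It vanishes near $|x|=t$, so it extends by zero to
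$[1,\infty)\times\R^d$. The regularity assertions follow from
Theorem~\ref{thm:local}(ii), since $\Psi$ is a diffeomorphism.

Finally, $t/(t^2-|x|^2)\le1/(t-|x|)$. For large $C$, the region $|x|\le t-C$ is
therefore mapped into $t'>t^*$. There the transformed solution is smooth and close
to $e_0$. Hence $\rho$ is comparable to the density of $\beta_*$. This completes the
proof of Theorem~\ref{thm:global}. \qed

\end{document}
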